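\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Infinite foliation connected sums]{Infinite foliation connected sums and the realization of Godbillon-Vey classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

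\begin{abstract}
We form the connected sum of infinitely many foliated spheres whose holonomy tends rapidly to the identity. An obstruction that can be moved onto smaller and smaller spheres is then forced to vanish.

We give two applications. First, in every codimension $q\ge3$ the Godbillon-Vey map $F\Gamma_q\to K(\R,2q+1)$ has a homotopy section. So all of Morita's discontinuous invariants of this class are surjective, and on a manifold with $q$ independent vector fields every real class of degree $2q+1$ is the Godbillon-Vey class of a foliation. Second, we prove Tsuboi's conjecture that the cycles carried by a flow bound in the discrete diffeomorphism group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The realization problem}
The Godbillon-Vey class assigns to a transversely oriented codimension-$q$ foliation of $M$ an element of $H^{2q+1}(M;\R)$. It varies continuously, and it is natural to ask which elements occur. The main aim of this paper is to show that for $q\ge3$ they all do, as soon as $M$ has $q$ independent vector fields. Everything is of class $C^\infty$.

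Let $B\Gamma_q^+$ and $F\Gamma_q$ classify the transversely oriented and the framed Haefliger structures of codimension $q$. With $\R$ regarded as a discrete group, the Godbillon-Vey class is a map
\[ GV\colon F\Gamma_q\to K(\R,2q+1). \]
It is surjective on $\pi_{2q+1}$, see \cite{Hurder,McMillan}. Pulling back from spheres, one realizes on a closed manifold the real multiples of rational classes. This does not reach the class on $S^{2q+1}\times S^{2q+1}$ with periods $1$ and $\sqrt2$. Classes of that kind are measured by Morita's \emph{discontinuous invariants}
\[ GV_k\colon H_{k(2q+1)}(F\Gamma_q;\Z)\to H_{k(2q+1)}(K(\R,2q+1);\Z)=\textstyle\bigwedge^k_\Q\R , \]
and the problem of their nontriviality for $k\ge2$ goes back to \cite{Morita}.

\subsection{Prescribing the Godbillon-Vey class}

\begin{theorem}\label{thm:A}
For every $q\ge3$, the map $GV\colon F\Gamma_q\to K(\R,2q+1)$ has a homotopy section. In particular, $GV_k$ is split surjective for every $k$.
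\end{theorem}

By Thurston's theorem \cite{ThurstonCMH}, a Haefliger structure of codimension at least $2$ whose normal bundle is that of a plane field is concordant to a regular foliation homotopic to that plane field. This gives the following.

\begin{corollary}
Let $\xi$ be a plane field of codimension $q\ge3$ with trivial normal bundle on a manifold $M$. Every class in $H^{2q+1}(M;\R)$ is the Godbillon-Vey class of a regular foliation homotopic to $\xi$.
\end{corollary}

For example, the periods can be chosen freely on a product of two or more copies of $S^{2q+1}$. We do not prove Theorem \ref{thm:A} for $q\le2$: the construction in Section \ref{sec:seed} uses a reflection in a third coordinate.

\subsection{The cycles carried by a flow}
The flow of a compactly supported vector field on $M$ maps $H_k(\R;\Z)=\bigwedge^k_\Q\R$ to the homology of the discrete group $\Diff_c(M)$. Tsuboi \cite{TsuboiFlow} proved that this map vanishes for $M=\R$, and conjectured the same in all dimensions; see the account in \cite[\S1.2]{Nariman}. Write $\overline{B\Diff}_c(M)$ for the classifying space of compactly supported foliated products.

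\begin{theorem}\label{thm:B}
Let $M$ have dimension at least $2$. For every compactly supported vector field on $M$ and every $k\ge1$, the map $H_k(\R;\Z)\to H_k(\overline{B\Diff}_c(M);\Z)$ is zero. Hence so is the map to the homology of the discrete group $\Diff_c(M)$.
\end{theorem}

The Haefliger-Thurston conjecture would imply this only for $k\le\dim M$.

\subsection{Infinite connected sums}
In the work of McMillan \cite{McMillan}, the obstruction to extending a Haefliger structure over a handle is a foliated sphere, and foliated spheres are added geometrically, by connected sum. For spheres obtained from compactly supported diffeomorphisms, the sum places the supports side by side. This can be done infinitely often if the diffeomorphisms tend rapidly to the identity. If such spheres $x_0,x_1,\dots$ are joined by equally small concordances, then $\sum_{n\ge0}x_n=\sum_{n\ge1}x_n$, and so $x_0=0$.

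The obstructions in both theorems are alternating functions of real numbers. Since $a\wedge b$ is unchanged by $\SL_2(\Q)$, which can move $(a,b)$ towards $0$, they have smaller and smaller representatives. Section \ref{sec:sums} makes this precise and proves Theorem \ref{thm:B}.

Theorem \ref{thm:A} needs two more ingredients. In Section \ref{sec:seed} we find Godbillon-Vey spheres that can be halved indefinitely while tending to the identity. In Section \ref{sec:deloop} we build a space, mapping to $B\Gamma^+_q$, in which the higher obstructions are again small. Section \ref{sec:obstructions} then removes all the obstructions.

\subsection{Previous work}
Continuous variation is due to Thurston \cite{ThurstonS3,Mizutani}. Its spherical form in higher codimension is due to Hurder \cite{Hurder}, and was made explicit by McMillan \cite{McMillan}. On $H_{2q+1}(B\Gamma_q^+)$, a direct summand $\R$ was found by Tsuboi for $q=1$, by Boullay for $q=2$ and by Hurder in general. These results are recalled by Kitano, Mitsumatsu and Morita \cite{KMM}, who prove a real analytic version for $q=1$. All of them concern $k=1$. We know of no published nonvanishing result for $GV_k$ with $k\ge2$ in our codimensions. For piecewise linear foliations of codimension one, Tsuboi \cite{TsuboiPL} showed that a rationality constraint does hold.

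Several of our tools are borrowed. Infinite repetition goes back to Mather \cite{Mather}, and rows of copies shifted by one conjugation are used by Tsuboi \cite{TsuboiC1}. The definition of summability imitates the solid and gaseous modules of Clausen and Scholze \cite{CS}. Section \ref{sec:seed} starts from Thurston's action as presented in \cite{Mizutani,McMillan}, and Lemma \ref{lem:H2} adapts Steinberg's calculus of central extensions \cite{Steinberg}.

\section{Basic Notions}

Throughout, $q\ge2$. Diagrams of spaces, their limits and colimits, and monoids in spaces are meant in the homotopy coherent sense \cite{HTT,HA}. In particular $\eq$ is the homotopy equalizer.

\subsection{Diffeomorphism groups and Haefliger structures}
We use the following results of Mather and Thurston \cite{ThurstonBAMS}. The identity component $\Diff_c(M)_0$ is perfect, and $F\Gamma_q$ is $(q+1)$-connected. For $M$ of dimension $q$, the lifts of $TM$ to Haefliger structures are the sections of a bundle over $M$ with fiber $F\Gamma_q$. Sending a foliated product to its Haefliger structure is a homology isomorphism from $\overline{B\Diff}_c(M)$ to the space of sections that are standard outside a compact set.

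In the same way, suspension of the action gives a map
\[ \mu\colon (B\Diff_c(\R^q)_0)^+\to\Omega^qB\Gamma_q^+ \]
on Quillen's plus construction of the discrete group. It turns juxtaposition of supports into connected sum. Up to a fixed nonzero factor, the Godbillon-Vey number of $\mu(x)$, for $x\in\pi_{q+1}$, is the value on $x$ of the Bott-Thurston cocycle \cite{Bott},
\begin{equation}\label{eq:gv}
 gv(g_0,\dots,g_{q+1})=\int_{\R^q}\lambda_1\,d\lambda_2\wedge\dots\wedge d\lambda_{q+1},
 \qquad \lambda_j=\log\frac{g_{j*}dx}{g_{0*}dx}.
\end{equation}
This cocycle is defined for all orientation preserving diffeomorphisms that preserve $dx$ outside a compact set.

We also need perfectness with parameters.

\begin{theorem}[{\cite[Theorem 1]{HRT}}]\label{thm:HRT}
On a manifold $M$ of dimension at least $2$ there are complete vector fields $X_1,\dots,X_4$, and smooth maps $\sigma_1,\dots,\sigma_4$ from a neighborhood of $\id$ in $\Diff_c(M)$ to $\Diff_c(M)$, such that $\sigma_j(\id)=\id$ and $g=\prod_j[\sigma_j(g),\exp X_j]$.
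\end{theorem}

\subsection{Weighted sets}
A \emph{weighted set} is a set $I$ with a function $w\colon I\to[2,\infty)$ whose sublevel sets are finite. A morphism $f\colon J\to I$ is a map with $w_J\le(w_If)^C$ and $w_If\le w_J^C$ for some $C$.

A function on $I$ is \emph{moderate} if it is $O(w^N)$ for some $N$, and \emph{negligible} if it is $O(w^{-N})$ for all $N$. A moderate $\kappa\colon I\to\N$ is \emph{large} if $2^{-\kappa}$ is negligible. The large functions are directed downwards, and \emph{slow} will mean large and sufficiently far down.

Give $\N=\{0,1,\dots\}$ the weight $n+2$, and $I\times\N$ the weight $w(i)+n$. For moderate $\ell$, give
\[ I[\ell]=\{(i,k):0\le k\le\ell(i)\} \]
the weight $w(i)$.

Our presheaves on weighted sets take finite disjoint unions to products, except for those used as sources of maps and in the localization of Section \ref{sec:long}. A presheaf \emph{over $I$} is one defined on the weighted sets mapping to $I$. We write sections as families, although they are not determined by their values at points. Thus $(Tx)_{i,n}=x_{i,n+1}$ denotes pullback by the shift of $I\times\N$.

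\begin{definition}
A presheaf $Q$ of abelian groups is \emph{summable} if $1-T$ is bijective on $Q(I\times\N)$ for all $I$. It has \emph{moderate sums} if for all $I$ and all moderate $\ell\colon I\to\N$ the sequence
\begin{equation}\label{eq:sums}
 0\to Q(I)\to Q(I[\ell])\xrightarrow{\ x_k-x_{k+1}\ }Q(I[\ell-1])\to0
\end{equation}
is exact.
\end{definition}

Exactness in the middle says that $x_k=x_{k+1}$ implies $x_0=x_\ell$. We call this \emph{moderate induction}. Together with surjectivity it gives unique partial sums of moderate length.

A summable presheaf has moderate sums. Indeed, the complement of $I[\ell-1]$ in $I\times\N$ is isomorphic to $I\times\N$, compatibly with $T$. So $1-T$ is bijective on the sections vanishing on that complement. These are the sections of $Q(I[\ell])$ with $x_\ell=0$, and they form a complement to $Q(I)$.

\subsection{Negligible families of diffeomorphisms}
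Let $U$ be an open box or $\R^q$. Define $G(U)(I)$ to be the group of families $(g_i)_{i\in I}$ in $\Diff_c(U)_0$, supported in a common compact set, such that $\|g_i-\id\|_{C^\nu}$ is negligible for each $\nu$. Put $G=G(\R^q)$.

For moderate $\kappa\ge0$ on $I$, let $G^\kappa(U)$ be the presheaf over $I$ defined in the same way with the weight $w2^\kappa$. A diagonal argument shows that, over $I$, $G$ is the directed union of the $G^\kappa$ with $\kappa$ large.

Let $r$ be the dilation $x\mapsto x/2$. Affine maps act on diffeomorphisms by conjugation. Let $G_\circ\subset G$ consist of the families supported in balls of negligible radius about $0$. Over $I$, it is the directed union of the groups $r^\kappa G^\kappa((-1,1)^q)$ with $\kappa$ large.

\begin{lemma}
All the groups $G(U)(I)$, $G^\kappa(U)(I)$ and $G_\circ(I)$ are perfect.
\end{lemma}
\begin{proof}
It is enough to treat $G(U)(I)$, and we may discard finitely many indices. Given $g$, take $\kappa$ slow, so that $v_i=2^{\kappa(i)}(g_i-\id)$ tends to $0$. For the maps of Theorem \ref{thm:HRT}, the quotient $(\sigma_j(\id+tv)-\id)/t$ extends smoothly to $t=0$. It is therefore bounded in $C^\infty_c(U)$ along the sequence $(2^{-\kappa(i)},v_i)$, and so $\sigma_j(g)\in G(U)(I)$.

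It remains to show that any $g$ agrees with $hgh^{-1}$ in the abelianization, where $h=\exp X$. We may assume that $X$ has compact support. Take $\kappa$ slow and put
\[ N=2^\kappa,\qquad k=\exp(X/N),\qquad \Psi=g\,(kgk^{-1})\cdots(k^{N-1}gk^{1-N}). \]
A composite of $N$ maps within $\epsilon\le1/N$ of the identity in $C^\nu$, $\nu\ge1$, is within $O(N\epsilon)$ of it. So $k$ and $\Psi$ lie in $G(U)(I)$, and $g\cdot k\Psi k^{-1}=\Psi\cdot hgh^{-1}$.
\end{proof}

\section{Infinite Connected Sums}\label{sec:sums}

Put $Y_\circ=(BG_\circ)^+$ and $\Theta_j=\pi_jY_\circ$. The spaces $Y_\circ(I)$ are simply connected. Through $\mu$, an element of $\Theta_j(I)$ is a family of foliated $(q+j)$-spheres with negligible holonomy.

Two facts will be used constantly. Inner automorphisms act trivially on homotopy groups, by simple connectivity. The product of two homomorphisms with commuting images induces the sum of their maps on homotopy groups, because the plus construction preserves finite products.

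\subsection{Existence and uniqueness}

\begin{proposition}\label{prop:summable}
Each $\Theta_j$ is summable.
\end{proposition}
\begin{proof}
A class in $\Theta_j(I\times\N)$, or a relation between classes, comes from some $H=r^\kappa G^\kappa((-1,1)^q)(I\times\N)$. We may take $\kappa$ nondecreasing in $n$, so that $T$ preserves $H$. Put $\delta=2^{-\kappa}$, and suppress the index $i$.

For surjectivity, let $h_n$ be translation by $\delta_n+2\sum_{m>n}\delta_m$ along the first axis, and put
\[ (\Sigma g)_n=\prod_{m\ge n}h_mg_mh_m^{-1}. \]
The factors have disjoint supports and tend to the identity in $C^\infty$. So the product is smooth, and $\Sigma\colon H\to G_\circ(I\times\N)$ is a homomorphism. The translations $h_n$ are negligible. Cut off at scale $2^{-\kappa'}$, with $\kappa'$ slow, they lie in $G_\circ$. As $\Sigma g=hgh^{-1}\cdot T\Sigma g$, we get $(1-T)\Sigma_*x=x$.

For injectivity, choose a negligible $\epsilon\ge2\delta$ such that $\delta\epsilon^{-N}$ is negligible for every $N$. Now let $h_n$ be the map that changes only the first coordinate, adding $4\delta_n/\epsilon_n^2$ to $1/(x_1+\epsilon_n)$. Its forward iterates carry $(-\delta_n,\delta_n)^q$ to disjoint subsets of $[-\epsilon_n,\epsilon_n]^q$, and on the latter cube $h$ agrees with an element of $G_\circ$. The derivatives of $h_n^m$ on the small cube, and those of its inverse on the image, grow polynomially in $m$. Hence
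\[ (\Sigma'g)_n=\prod_{m\ge0}h_n^mg_{n+m}h_n^{-m} \]
defines a homomorphism $H\to G_\circ(I\times\N)$. It satisfies $\Sigma'g=g\cdot h(\Sigma'Tg)h^{-1}$, so $\Sigma'_*(1-T)x=x$.
\end{proof}

\subsection{Long paths}\label{sec:long}
We cannot form such sums inside a box of fixed size. We therefore adjoin the moderate ones formally. Let $\Lambda$ be the localization \cite[5.5.4]{HTT} of all presheaves of spaces onto those $V$ that take finite disjoint unions to products and satisfy
\[ V(I)\xrightarrow{\ \simeq\ }\eq\bigl(V(I[\ell])\rightrightarrows V(I[\ell-1])\bigr), \]
where the two arrows are $v_k$ and $v_{k+1}$.

The maps being inverted go from finite colimits of representables to representables. They are stable under pullback along morphisms of weighted sets, and they are equivalences on the one-point set $*$. It follows that $\Lambda$ commutes with filtered colimits, with finite products and with restriction to presheaves over $I$, and that it does not change the value at $*$.

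Let $Y(U)$ be the simply connected cover of the base point component of $\Lambda(BG(U))^+$. Define $Y$ and $Y^\kappa$ likewise, and put
\[ \Pi_j=\pi_jY,\qquad \Pi_j^\kappa=\pi_jY^\kappa . \]
These have moderate sums, because the first map of \eqref{eq:sums} is split injective, which breaks up the long exact sequence of the equalizer. Over $I$ we have $\Pi_j=\colim_\kappa\Pi^\kappa_j$. So finitely many classes and relations in $\Pi_j$ always come from $\Pi_j^\kappa$ for slow $\kappa$.

The two facts stated at the start of the section remain true, since they hold for presheaves over $I$ before applying $\Lambda$. By Proposition \ref{prop:summable}, $Y_\circ$ is already local.

\subsection{Moving a small sphere}
Call a family of affine maps \emph{bounded} if it lies in a compact subset of the orientation preserving affine group. Let $0\le k\le\kappa$ be functions on $I$. Suppose given for each $i$ a finite set $\mathcal A_i$ of maps $\beta r^{k(i)}$, with the $\beta$ bounded. Assume that for every box $U$, each set $\alpha U$ with $\alpha\in\mathcal A_i$ meets a bounded number of the others.

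Such a family defines an operator $\sum_{\alpha\in\mathcal A}\alpha$ on $\Pi^\kappa_j(I)$. A given class comes from some $Y^\kappa(U)$. Split $\mathcal A$ into finitely many subfamilies in which the sets $\alpha U$ are disjoint. Each subfamily gives a homomorphism $g\mapsto\prod\alpha g\alpha^{-1}$, and we add the induced maps. Passing to common refinements shows that the result is independent of the splitting and additive in $\mathcal A$. It is also compatible with pullback and composition.

\begin{lemma}\label{lem:move}
Let $x\in\Pi_j^\kappa(I)$, let $k\le k'\le\kappa$ be large, and let $\alpha$ be a bounded family of affine maps. If $0\le\kappa'\le k$ and $\kappa'=o(k)$ at infinity, then
\[ \alpha r^kx=r^kx=r^{k'}x\quad\text{in }\Pi_j^{\kappa'}(I). \]
\end{lemma}
\begin{proof}
Suppose first that $\alpha_i=\exp\xi_i$, where the affine vector fields $\xi_i$ lie in a small fixed neighborhood of $\partial_1$. Put $\tau=\exp(2^{-k}\xi)$. The maps $\tau^nr^k$ with $0\le n<2^k$ have bounded overlaps, and
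\[ \alpha r^kx-r^kx=(\tau-1)\sum_n\tau^nr^kx . \]
On any box $\tau$ agrees with an element of $G^{\kappa'}(I)$, so the right side is zero. Every bounded family is a finite product of such families and their inverses. This proves the first equality. The second follows from the case $\alpha=r$ by moderate induction.
\end{proof}

Taking $\kappa'=0$, we obtain a natural endomorphism of $\Pi_j$,
\[ ex=r^kx\qquad(k\text{ slow}). \]
It is idempotent, and $\alpha e=e=e\alpha$ for bounded $\alpha$.

\begin{proposition}\label{prop:e}
The map $\Theta_j\to\Pi_j$ is an isomorphism onto $e\Pi_j$. In particular, bounded families of linear maps act trivially on $\Theta_j$.
\end{proposition}
\begin{proof}
As $Y_\circ$ is local, $r^k$ induces $\bar r^k\colon\Pi^k_j\to\Theta_j$ for large $k$, and every class of $\Theta_j$ is some $\bar r^kx$. So the image is $e\Pi_j$. If $r^kx=0$ in $\Pi_j$, then it is zero in $\Pi_j^{\kappa'}$ for some large $\kappa'=o(k)$. By Lemma \ref{lem:move}, $r^{k-\kappa'}x=0$ there. Applying $\bar r^{\kappa'}$ gives $\bar r^kx=0$.
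\end{proof}

\subsection{Application to flows}
We recall a fact about maps from a torus $\T^k$ to a simple space $V$. The suspension of $\T^k$ splits into its cells, so the collapse map gives an injection $\pi_kV\to[\T^k,V]$. Suppose that $f\colon\T^k\to V$ is null-homotopic on each proper coordinate subtorus. By induction on skeleta it is then null on the $(k-1)$-skeleton, and so it comes from a unique class $o(f)\in\pi_kV$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $Z$ be the vector field. The group $\bigwedge_\Q^k\R$ is generated by tori. By the Mather-Thurston theorem, it suffices to show that for each $t\in\R^k$ the foliated product over $\T^k$ with holonomy $\exp(t_1Z),\dots,\exp(t_kZ)$ gives a null-homotopic map to the space of sections.

Suppose first that $M=\R^q$. Let $\kappa$ be large and let $t\colon I\to\R^k$ be negligible for the weight $w2^\kappa$. The flow of $r^\kappa Z$ gives a map $\T^k\to Y_\circ(I)$. We show by induction on $k$ that it is null-homotopic. For $k=1$ this is simple connectivity.

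For $k\ge2$ we have a class $o(t)\in\Theta_k(I)$, natural in $I$. By Proposition \ref{prop:e} it is unaffected by a bounded change of $\kappa$. For an integer matrix $A$ we have $o(At)=\det(A)\,o(t)$. So $o$ is invariant under $\SL_k(\Z)$ and under $\operatorname{diag}(2,\frac12,1,\dots,1)$, which generate a dense subgroup of $\SL_k(\R)$. By compactness of the sphere, this subgroup has a finite subset containing, for each vector $v$, some $A$ with $|Av|\le|v|/2$.

Use these matrices to extend $t$ to $I\times\N$, with $t_{i,n+1}=A_{i,n}t_{i,n}$ and $|t_{i,n}|\le2^{-n}|t_i|$. Extend $\kappa$ by $\kappa(i)+\lfloor\sqrt n\rfloor$. Partitioning $I\times\N$ according to $A_{i,n}$, we see that the resulting class is fixed by $T$. It vanishes by Proposition \ref{prop:summable}, and hence so does $o(t)$.

Taking $I=*$, all our tori are null in $\Omega^qB\Gam_q^+$. To add the framing, induct on $k$ again. The class $o(t)\in\pi_{q+k}F\Gamma_q$ now lies in the image of $\pi_{q+k}\mathrm{SO}(q)$, a finitely generated group. It is divisible in that group, since we can divide $t_1$. So it is zero.

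For general $M$, a partition of unity joins $Z$ to $0$ through finitely many vector fields, with consecutive ones $Z',Z''$ agreeing outside a small closed ball $B$ in a chart $\R^q$. Multiply both by a cutoff function equal to $1$ near $B$. By the first part, the resulting families of sections are homotopic relative to the boundary of a large ball. They agree on the annulus between this boundary and $B$, which is a collar, so they are also homotopic relative to the complement of $B$. This homotopy joins the families belonging to $Z'$ and $Z''$.
\end{proof}

\section{A Divisible Form of Thurston's Construction}\label{sec:seed}

From now on $q\ge3$. In this section we prove the following.

\begin{proposition}\label{prop:seed}
There is $x\in\Theta_{q+1}(\N)$ with $x=2Tx$ and $gv(x_0)\ne0$.
\end{proposition}

It suffices to solve $x=2^qTx$ in $\Theta_{q+1}\otimes\Q$, with $gv\neq0$, for the indices $n\ge n_0$. One then clears denominators, shifts the indices, and inserts the intermediate multiples by powers of $2$. We will therefore discard finitely many indices when convenient.

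\subsection{Small elements of $\SL_2$}
Let $\mathcal S$ be the group of sequences in the universal cover of $\SL_2(\R)$ whose distance to $1$ is negligible for the weight $2^{\sqrt n}$. Let $\mathcal S_\infty$ be its quotient by the eventually trivial sequences.

\begin{lemma}\label{lem:H2}
The groups $\mathcal S$ and $\mathcal S_\infty$ are perfect, and conjugation by $\operatorname{diag}(1,-1)$ acts trivially on $H_2(\mathcal S_\infty)$.
\end{lemma}
\begin{proof}
Let $R$ be the ring of negligible sequences for this weight, modulo the eventually zero ones. Any finitely many elements of $R$ are multiples of a common non-zero-divisor in $R$. Every element of $\mathcal S_\infty$ is uniquely a product $l(b)h(\lambda)u(a)$ of lower unipotent, diagonal and upper unipotent matrices, with $a,b,\lambda-1\in R$. Moreover
\begin{equation}\label{eq:ul}
 u(a)l(b)=l(b/\lambda)\,h(\lambda)\,u(a/\lambda),\qquad\lambda=1+ab .
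\end{equation}
The unipotents are commutators with diagonal elements, and they generate. So $\mathcal S_\infty$ is perfect, and then so is $\mathcal S$.

The conjugation acts by $\pm1$ on each of the three abelian subgroups, hence trivially on their second homology. Let $A$ be the quotient of $H_2(\mathcal S_\infty)$ by the images of these three homology groups. We show that $A=0$ by splitting the corresponding central extension, in which the three subgroups have abelian preimages.

On the preimage of $u(R)$, let $\Delta_c$ be conjugation by $h(\sqrt{1+c})$ minus the identity. These endomorphisms commute and kill $A$, and $\Delta_c$ covers multiplication by $c$. Put $\hat u(ca)=\Delta_c\tilde a$ for any lift $\tilde a$ of $u(a)$. If $ca=c'a'$, write $a=\epsilon b$ and $a'=\epsilon b'$ with $\epsilon$ a non-zero-divisor. Then
\[ \Delta_c\tilde a=\Delta_\epsilon\Delta_c\tilde b=\Delta_\epsilon\Delta_{c'}\tilde b'=\Delta_{c'}\tilde a' . \]
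So $\hat u$ is a well defined lift, additive and equivariant under the diagonal. Define $\hat l$ likewise.

Lifting \eqref{eq:ul} defines a lift $\hat h(a,b)$ of $h(1+ab)$. Conjugating by the diagonal, and using the additivity of $\hat u$ and $\hat l$, we obtain for $\nu\in1+R$ and $c\in R$
\begin{gather*}
 \hat h(\nu a,b)=\hat h(a,\nu b),\\
 \hat h(a,b+\lambda c)=\hat h(a,b)\hat h(a,c),\qquad
 \hat h(a+\lambda c,b)=\hat h(a,b)\hat h(c,b).
\end{gather*}
With $\nu=1+\lambda c$ these give $\hat h(ac,b)=\hat h(a,bc)$. Using a common divisor again, $\hat h(a,b)$ depends only on $\lambda$, and it is multiplicative in $\lambda$. The products $\hat l\hat h\hat u$ thus form a subgroup, which splits the extension.
\end{proof}

\subsection{Thurston's action}
Put $d=q-2$. Write $\R^q=\R^2\times\R^d$, with polar coordinates $(\rho,\theta)$ on the first factor and coordinates $y$ on the second. Choose a smooth function $g(\rho,y)$, even in each $y_i$, that equals $1$ near $\rho=0$ and outside a compact set. For $|y|\le1$ we require $g$ to be independent of $y$ and to vanish near $\rho=1$.

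In the linear vector fields $a(\theta)\rho\partial_\rho+b(\theta)\partial_\theta$ of $\mathfrak{sl}_2$, replace $\rho\partial_\rho$ by $g\rho\partial_\rho$. This defines an action of $\SL_2(\R)$. Each element acts linearly outside a compact set, and the rotations act linearly everywhere.

Let $Z$ be $g\rho\partial_\rho$ for $\rho\le1$ and zero for $\rho\ge1$. Let $f\ge0$ be a nonzero radial function supported in $|y|<1$. The fields $Z_0=fZ$ and $Z_i=y_ifZ$ commute with each other and with $\SL_2(\R)$. We get an action $\psi$ of $\SL_2(\R)\times\R^{d+1}$.

Put $\eta=\dv(g\rho\partial_\rho)$. The symmetric matrices in $\mathfrak{sl}_2$ give fields $H,X$ of divergence $(\eta-2)\cos2\theta$ and $(\eta-2)\sin2\theta$. Hence
\[ \int\dv H\;d(\dv X)\,d(\dv Z_0)\cdots d(\dv Z_d)
 =\pm2\pi\int_0^2\eta^d(\eta-2)^2\,d\eta\int f^{d+1}dy\ne0 . \]
By van Est's theorem, $\psi^*gv$ is therefore a nonzero multiple of the product of the Euler class and the volume class of $\R^{d+1}$.

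Finally, let $W=(\Z/2)^d\subset\mathrm{SO}(q)$ be generated by the maps $w_i$ that change the signs of both $\theta$ and $y_i$. It normalizes the action. The element $w_i$ acts on $\SL_2$ as in Lemma \ref{lem:H2}, negates $Z_i$, and fixes the other $Z_j$.

\subsection{Passing to spheres}
Thurston uses $\psi$ over a surface of nonzero Euler number. We replace the surface by a small disc bounding the rotation through $2\pi/2^n$, together with a telescope joining this rotation to a full turn.

Let $\Sigma'_n$ be the wedge of circles $c_1,\dots,c_n$, with cylinders attached to impose $c_1^2=1$ and $c_k^2=c_{k-1}$. Let $\Sigma_n$ be obtained by attaching a disc to $c_n$. Indexing the circles and cylinders by the weighted set $J=\{(n,k):1\le k\le n\}$, with weight $n+2$, makes these into presheaves $\Sigma'\subset\Sigma$ over $\N$. They are finite colimits of representables.

Each $w_i$ acts on them by reflecting all circles and the disc. There is an equivariant map $\Sigma_n\to\Sigma_{n+1}$, which includes the telescope and sends the old disc over the new cylinder and twice over the new disc.

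\begin{proof}[Proof of Proposition \ref{prop:seed}]
Let $L(I)$ be the group of bounded families in $\SL_q(\R)$. It is perfect, being generated by bounded families of elementary matrices. By Proposition \ref{prop:e} it acts trivially on the homotopy of $Y_\circ(I)$. So it acts nilpotently, hence trivially, on the homology. Comparing Serre spectral sequences, we get a fiber sequence of rationalizations
\begin{equation}\label{eq:fib}
 Y_{\circ\Q}\to\hat Y=\bigl(B(G_\circ\rtimes L)^+\bigr)_\Q\to(BL^+)_\Q .
\end{equation}

We first construct a map into $\hat Y$. At the index $n$, conjugate $\psi$ by $r^{\lfloor\sqrt n\rfloor}$, and restrict it to the lattice $2^{-n}\Z^{d+1}\subset\R^{d+1}$. This maps $(\mathcal S\times\Z^{d+1})\rtimes W$ to $G_\circ\rtimes L$. It does the same with all families of rotations in place of $\mathcal S$. We let the shift act on $\hat Y$ by $T$ followed by the bounded dilation that corrects the scale. On $\Theta_j$ this is still $T$.

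Send $c_k$ to the rotation through $2\pi/2^k$. This defines an equivariant map $\Sigma'\times\T^{d+1}\to\hat Y$, where $W$ acts trivially on the target. On the circle $c_n$ it factors through $(B\mathcal S^+)_\Q\times\T^{d+1}$.

This circle has an equivariant null-homotopy in $(B\mathcal S^+)_\Q$. Two such null-homotopies differ by an element of $H_2(\mathcal S;\Q)$ that is negated by the reflection. By Lemma \ref{lem:H2}, they agree after finitely many indices are discarded. So we get a map from the homotopy quotient,
\[ S^1\times(\Sigma\times\T^d)_{hW}\to\hat Y, \]
where $S^1$ belongs to $Z_0$. It is homotopic to its shift, composed with $\Sigma_n\to\Sigma_{n+1}$ and with the doubling of all $d+1$ circles.

The projection of this map to the base of \eqref{eq:fib} factors through $\Sigma_{hW}$. That is rationally acyclic, because $w_1$ negates every cell other than the vertex. So the map lifts canonically to the fiber. Moreover, the $W$-invariant rational homology of $\Sigma\times\T^d$ is that of $P=\Sigma\wedge S^d$. We have thus obtained a map
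\[ \phi\colon S^1\times P\to Y_{\circ\Q} \]
over $\N$, with the same compatibility.

Next we extract a sphere. Of two maps from finite colimits of representables to $Y_\circ$, one can be translated by an inner automorphism so that their supports are disjoint. Hence all Whitehead products between such maps vanish. It follows that the fundamental group of each component of $\Map(P,Y_{\circ\Q})$ is canonically
\[ Q=\pi_1\Map_*(P,Y_{\circ\Q}). \]
So $\phi$ gives a class $\gamma\in Q$ with $\gamma=2^{d+1}\tau\gamma$, where $\tau$ is induced by the shift and by $\Sigma_n\to\Sigma_{n+1}$.

The cofiber sequence $\Sigma'\to\Sigma\to S^2$ gives an exact sequence
\[ N_2\to\Theta_{q+1}(\N)\otimes\Q\to Q\to N_1,\qquad N_j=\pi_j\Map_*(\Sigma'\wedge S^d,Y_{\circ\Q}), \]
and $\tau=2T$ on the second term. Each $N_j$ is an extension of a kernel by a cokernel of $\sigma-2$ on $\Theta_*(J)\otimes\Q$. Here $(\sigma v)_{n,k}=v_{n,k-1}$, with $v_{n,0}=0$. On these kernels and cokernels
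\[ 1-2^{d+1}\tau=1-\sigma^{d+1}T . \]
The right side is a difference operator along finite chains of moderate length, on each of which $n$ changes by a factor of at most $2$. It is bijective by \eqref{eq:sums}. So $\gamma$ comes from a class $x$ with $x=2^qTx$.

At a single index, $\Sigma_n$ is a homotopy $2$-sphere on which the Euler class takes the value $\pm1$. Thus $gv$ is nonzero on $\Sigma_n\times\T^{d+1}$, and so $gv(x_n)\neq0$.
\end{proof}

\section{Delooping}\label{sec:deloop}

The space $Y$ is not evidently a $q$-fold loop space, because moving one box relative to another is not a negligible operation. We repair this by making translation invariance part of the data, at all slowly decreasing scales.

\subsection{Translation invariant families}
Let $s_1,\dots,s_q$ be the unit translations, which generate an action of $\Z^q$ on $Y$. The homotopy fixed points $Y^{h\Z^q}$ have an endomorphism $\Phi$: restrict to $2\Z^q$ and apply $r$.

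\begin{proposition}\label{prop:Eq}
$Y^{h\Z^q}$ is a presheaf of $E_q$-algebras, and $\Phi$ is an $E_q$-map. The composite $Y^{h\Z^q}(*)\to Y(*)\xrightarrow{\mu}\Omega^qB\Gamma^+_q$ is an $E_q$-map.
\end{proposition}
\begin{proof}
We first work in one direction. Let $A=\coprod_{a\in\N}A_a$ be a graded monoid with an element $t\in A_1$. Let $A_+$ be the colimit of the $A_a$ under right multiplication by $t$, and $A_\infty$ their colimit under both multiplications. Left multiplication induces a self-map $s$ of each, and $A_\infty=A_+[s^{-1}]$.

Regard $t$ as a functor $B\N\to BA$, and let $C$ be its monoid of endomorphisms. A point of $C$ is an element $a$ with a path $ta\simeq at$. Let $\tau\in C$ be $t$ with the constant path. The telescope $C_\infty$ of $C$ under right multiplication by $\tau$ is
\[ \Z\times\eq(1,s\colon A_+\rightrightarrows A_+). \]
On this equalizer $s$ is homotopic to the identity. So the equalizer is $A_\infty^{h\Z}$, and left multiplication by $\tau$ is invertible on $C_\infty$. Hence $C_\infty$ is its own space of $C$-module endomorphisms, that is, it is the monoid $C[\tau^{-1}]$.

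Taking degree zero makes $A_\infty^{h\Z}$ a monoid, by a functor of $(A,t)$ that preserves finite products. Restriction along $2\colon\N\to\N$ is a natural monoid map to $A_\infty^{h2\Z}$, which is the value of the functor on $(\coprod A_{2a},t^2)$. If $A$ consists of the Moore loops of integer length in a space $V$, then $C\to A\to\Omega V$ inverts $\tau$. So the forgetful map $A_\infty^{h\Z}\to\Omega V$ is a natural monoid map.

Under juxtaposition, the presheaves $Y((0,a_1)\times\dots\times(0,a_q))$ carry $q$ commuting structures of this kind. Since the functor preserves products, we can apply it in each direction in turn. We get $q$ commuting monoid structures on $Y^{h\Z^q}$, that is, an $E_q$-structure \cite[5.1.2.2]{HA}. It is preserved by $\Phi$.

For the last claim, fix a null-homotopy of the point foliation $\T^q\to B\Gamma_q^+$, which exists by the connectivity of $F\Gamma_q$. Then $\mu$ is a map to $q$-fold Moore loops that respects juxtaposition, and naturality applies.
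\end{proof}

For a presheaf $V$ of pointed spaces with an endomorphism $\Phi$, put
\[ EV(I)=\colim_{\kappa\text{ large}}\ \eq\bigl(V(I[\kappa])\rightrightarrows V(I[\kappa-1])\bigr), \]
where the arrows are $v_l$ and $\Phi v_{l+1}$, and the transition maps are restrictions. The functor $E$ preserves fiber sequences.

\begin{definition}
Let $X=EX'$, where $X'$ is the $q$-fold delooping of the identity component of $Y^{h\Z^q}$.
\end{definition}

Evaluation at $l=0$ and Proposition \ref{prop:Eq} give a map $X(*)\to B\Gamma_q^+$. Also $\Omega^{q+1}X=E(\Omega Y^{h\Z^q})$.

\subsection{The layers}
The skeleta of $\T^q$ give a finite $\Phi$-equivariant tower for $Y^{h\Z^q}$. Its layers are products of factors $\Omega^{|P|}Y$, one for each $P\subset\{1,\dots,q\}$. On the homotopy groups of such a factor, $\Phi$ acts by
\[ F=F_P=r\prod_{a\in P}(1+s_a),\qquad Fe=eF=2^{|P|}e . \]
Note that $F^k$ is the sum over a grid of $2^{k|P|}$ copies of size $2^{-k}$. It therefore makes sense on $\Pi^p_j$ for any function $k\le p$.

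Consider the map
\begin{equation}\label{eq:dF}
 \colim_\kappa\Pi_j(I[\kappa])\to\colim_\kappa\Pi_j(I[\kappa-1]),\qquad (x_l)\mapsto(x_l-Fx_{l+1}).
\end{equation}
It is surjective. Indeed, lift a target $y$ to $\Pi^p_j$ with $p$ slow, and take $x_l=\sum_{l\le n<p}F^{n-l}y_n$. Call the kernel $Q^P_j(I)$. Then $\Omega^{q+1}X$ has a finite tower whose layers have as homotopy presheaves the $Q_j^P$. These have moderate sums, since the source and target of \eqref{eq:dF} do.

For large $p$ and $y\in\Pi^p_j(I)$, put
\[ \langle y\rangle_p=(F^{p-l}y)_{l\le p}\in Q^P_j(I). \]
By moderate induction in $\Pi^p_j$, every $x\in Q^P_j(I)$ is $\langle x_p\rangle_p$ for slow $p$ and a suitable lift of $x$ to $\Pi_j^p$. For $P=\emptyset$, the coordinates with $l\le p/2$ all equal $ex_p$, so $Q^\emptyset_j=\Theta_j$.

A translation of $y$ by a fixed vector becomes negligible in the coordinates $l\le p/2$. So it does not change $\langle y\rangle_p$, and we obtain
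\begin{equation}\label{eq:thin}
 \langle y\rangle_p=\langle Fy\rangle_{p-1}=2^{|P|}\langle ry\rangle_{p-1}.
\end{equation}

The idempotent $e$ splits $Q^P_j$ in two. We treat the summands in turn.

\begin{lemma}\label{lem:eQ}
$eQ^P_j$ is summable.
\end{lemma}
\begin{proof}
It is the kernel of a natural map between presheaves $\colim\Theta_j(I[\kappa])$ and $\colim\Theta_j(I[\kappa-1])$. On $I\times\N$ we may restrict to those $\kappa$ that are nondecreasing in $n$. Then $(I\times\N)[\kappa]$ is a union of rays for the shift, and so has the form $I'\times\N$. The same holds for $\kappa-1$. Now apply Proposition \ref{prop:summable}.
\end{proof}

For the other summand we specify the index set. Let
\[ \J_c=\{(n,m)\in\N^2:n\le m+cm^2\}, \]
with weight $m+2$. For a presheaf $V$, write $V(\J)=\colim_{c\to0}V(\J_c)$. Let $T$ and $T'$ be the shifts by $(0,1)$ and $(1,1)$. The row $n=0$ is a copy of $\N$ that splits off, compatibly with $T$.

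\begin{lemma}\label{lem:fade}
For $a,b\ge1$, the operator $1-2^aT^b$ is bijective on $(1-e)Q^P_j(\J)$.
\end{lemma}
\begin{proof}
We may assume $P\neq\emptyset$. Replacing $2^aT^b$ by a power, we may assume $a=a'|P|$. Put $N=2^a$.

Take $x\in Q^P_j(I)$ with $ex=0$, for any $I$. Write $x=\langle y\rangle_p$ with $p$ slow and $ey=0$. The family $r^ky$, indexed by the $k\ge0$ with $p/2-a'\le k\le p$, is zero in $\Pi_j$. So it is zero in $\Pi_j^{p'}$ for some large $p'\le p/2$. Put $K=\lfloor(p-p')/a'\rfloor$ and
\[ z_k=\langle r^{a'k}y\rangle_{p-a'k}\qquad(0\le k\le K). \]
By \eqref{eq:thin},
\begin{equation}\label{eq:chain}
 z_0=x,\qquad z_k=Nz_{k+1},\qquad z_K=0 .
\end{equation}

For surjectivity, do this on $\J_c$ with $p\le m/2b$. Extend $z$ by zero to $k>K$ and outside $\J_c$. The moderate sum
\[ v_{n,m}=-\sum_{k\ge1}(z_k)_{n,m-bk} \]
satisfies $v-NT^bv=x$ by \eqref{eq:chain}, and so does $(1-e)v$.

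For injectivity, let $x=NT^bx$ on $\J_c$. Outside a finite subset of $\J_{c/8}$ we can form the family
\[ x^{(k)}_{n,m}=x_{n,m-bk}\qquad(0\le k\le m/2b), \]
and $x^{(k+1)}=Nx^{(k)}$. Apply the construction to this family. Choose $p\le m/2b$ and $p'$ to depend only on $(n,m)$, with $p$ so slow that $y^{(k+1)}=Ny^{(k)}$ in $\Pi^p_j$. Then
\[ z^{(k+1)}_{k+1}=Nz^{(k)}_{k+1}=z^{(k)}_k , \]
and moderate induction gives $x=z^{(K)}_K=0$. Thus $x$ is supported on a finite subset of $\J_{c/8}$. A power of $T$ kills it, so it vanishes.
\end{proof}

\section{Removing the Obstructions}\label{sec:obstructions}

\subsection{A diagram of lattices}
For a finite set $\Omega\subset[0,1)$, let $\Lambda_\Omega$ be the free abelian group on $u$ and on symbols $v_\alpha$, $\alpha\in\Omega$. Let $U$ be multiplication by $2$, and for $\beta\in\{0,1\}^\Omega$ put
\[ S_\beta u=2u,\qquad S_\beta v_\alpha=v_\alpha+\beta_\alpha u . \]
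This is an action of the monoid $D$, the product of the free monoid on $U$ with the free monoid on the $S_\beta$. Define $\beta(n)$ by the binary expansions $\alpha=\sum_{n\ge0}\beta(n)_\alpha2^{-n-1}$.

Let $A$ be a pointed $D$-space and $V$ a presheaf of pointed spaces. The space $\Map_*(A,V(\J))$ has two commuting operators,
\[ \mathbf Uf=T\circ f\circ U,\qquad \mathbf Sf=T'\circ f\circ S_{\beta(n)} . \]
The second is defined using the finite partition of $\J$ by the value of $\beta(n)$. Let $\M(A,V)$ be the space of their homotopy fixed points. It takes colimits in $A$ to limits, and it preserves fiber sequences in $V$. Enlarging $\Omega$, with the new digits acting trivially, does not change it.

\begin{definition}
A $D$-module $H$, finitely generated over $\Z$, is \emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item $U$ is topologically nilpotent on the $2$-adic completion of $H$.
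\item $H\otimes\Q$ has a finite filtration on each quotient of which $U=2^j$ and all $S_\beta=2^i$, for some $j\ge1$ and $0\le i\le j$.
\end{enumerate}
It is \emph{invisible} if moreover $i<j$ on every quotient. A connected pointed $D$-space is invisible if its reduced homology groups are.
\end{definition}

Both kinds of module form Serre classes. Each is closed under passing to the reduced homology of Eilenberg-MacLane spaces. Tensor and torsion products of an invisible module with an admissible one are invisible. So a simply connected $D$-space is invisible exactly when its homotopy groups are, and in that case its loop space is invisible too.

\subsection{Vanishing}

\begin{lemma}\label{lem:koszul}
Let $H$ be an invisible module and let $Q=Q^P_k(\J)$. The Koszul complex of $1-\mathbf U$ and $1-\mathbf S$ is acyclic on $\operatorname{Hom}(H,Q)$ and on $\operatorname{Ext}(H,Q)$.
\end{lemma}
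\begin{proof}
Filter $H$ by its torsion subgroup and by saturated submodules. We may then assume that $H$ is finite, or that it is free with $U=2^j$ and $S_\beta=2^i$, where $i<j$.

A finite $H$ is the sum of a part on which $U$ is nilpotent and a part of odd order on which $U$ is invertible. On the latter, $U^b=2^b=1$ for some $b$, so that $\mathbf U^b=T^b=2^bT^b$. Thus $1-\mathbf U$ is bijective, by Lemma \ref{lem:eQ} for $eQ$ and by Lemma \ref{lem:fade} for $(1-e)Q$.

For free $H$ the operators are $1-2^jT$ and $1-2^iT'$. The first is bijective on $(1-e)Q$. It is also bijective on sections of finite support, so in $eQ$ we may work modulo these. Then the shift $T''$ by $(j,j-i)$ is defined. As $j>i$, its orbits are rays along which the weight grows linearly. So $1-T''$ is bijective, by Lemma \ref{lem:eQ}. But
\[ (2^iT')^j=(2^jT)^i\,T'' , \]
so $1-T''$ lies in the ideal generated by our two operators. It therefore acts by zero on the Koszul cohomology, which must vanish.
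\end{proof}

\begin{proposition}\label{prop:null}
If $A$ is invisible and $(q+1)$-connected, then $\M(A,X)$ is contractible.
\end{proposition}
\begin{proof}
We show by downward induction on $k\le q+1$ that $\M(A,\Omega^kX)$ is contractible for all invisible $(q+1-k)$-connected $A$.

For $k=q+1$, use the finite tower of $\Omega^{q+1}X$ and the Postnikov towers of its layers. They reduce the claim to Eilenberg-MacLane presheaves on the $Q^P_j$. In that case it follows from Lemma \ref{lem:koszul} and the universal coefficient theorem.

For the step, the bar construction on $\Omega A$ filters $A$ with quotients $\Sigma^a(\Omega A)^{\wedge a}$, $a\ge1$. These are suspensions of invisible $(q-k)$-connected spaces, to which the case $k+1$ applies.
\end{proof}

\subsection{Proof of the realization theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We first lift the spheres of Proposition \ref{prop:seed} to $X$. For a presheaf $V$, let $RV$ be the space of based loops $\gamma$ in $V(\N)$ together with a homotopy $\gamma\simeq T\gamma^2$. The class $x\in\Theta_{q+1}(\N)=Q^\emptyset_{q+1}(\N)$ lifts to some $\bar x\in\pi_qR(EY)$.

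The obstruction to lifting $\bar x$ to $R(E(Y^{h\Z^q}))$ lies in $\pi_{q-1}$ of the fiber. This group has a finite filtration by subquotients of the kernels and cokernels of $1-2T$ on the $Q^P_j(\N)$ with $P\ne\emptyset$. By Lemma \ref{lem:fade} only $eQ^P_j$ contributes, and there $\Phi=2^{|P|}$. So the obstruction is killed by a product $p(\Phi)$ of factors $\Phi-2^a$ with $a\ge1$.

Hence $p(\Phi)\bar x$ lifts. Its image in $\Theta_{q+1}(\N)$ is $p(1)x$, and $p(1)\ne0$. We obtain a map $S^{2q+1}\to X(\N)$, homotopic to twice its shift, whose Godbillon-Vey numbers are $c\,2^{-m}$ with $c\neq0$.

Let all generators of $D$ act on $S^{2q+1}$ by the same map of degree $2$. Pulling back along $(n,m)\mapsto m$ gives a point of $\M(S^{2q+1},X)$.

Now let $H=\frac1k\Lambda_\Omega$ for some $k\geq1$, and let $K=K(H,2q+1)$. The element $u$ gives an equivariant map $S^{2q+1}\to K$. The homotopy groups of its fiber $A$ are $H/\Z u$ and the finite higher homotopy groups of the sphere. These are invisible. For the finite groups, note that the telescope of the degree $2$ map inverts $2$. So $A$ is invisible, and it is $(2q-1)$-connected.

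By Ganea's construction \cite{Ganea}, $K$ is built equivariantly from $S^{2q+1}$ by successively attaching cones on the joins $A*\Omega K*\dots*\Omega K$. These are invisible, since $H$ is admissible. By Proposition \ref{prop:null}, restriction is an equivalence
\[ \M(K,X)\xrightarrow{\ \simeq\ }\M(S^{2q+1},X). \]

The lattices $H$ form a directed system. Their union is the rational vector space $H_\infty$ with basis $u$ and all the $v_\alpha$, $\alpha\in[0,1)$. Our point therefore extends coherently over all of them. Evaluating at $(n,m)$, for $n\le m$, gives maps
\[ f_{n,m}\colon K(H_\infty,2q+1)\to X(*)\to B\Gamma_q^+ . \]

Let $\phi_{n,m}\colon H_\infty\to\R$ be the Godbillon-Vey class of $f_{n,m}$. We have $\phi_{n,m}(u)=c\,2^{-m}$, and invariance under $\mathbf S$ gives
\[ \phi_{n,n}(v_\alpha)=\phi_{n+1,n+1}(v_\alpha)+c\,\beta(n)_\alpha2^{-n-1}. \]
The sequence $\phi_{n,n}(v_\alpha)$ is computed by \eqref{eq:gv} on a class of $\Theta_{q+1}(\N)$, and hence on a finite chain of negligible families. It therefore tends to $0$. Summing over $n$,
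\[ \phi_{0,0}(v_\alpha)=c\,\alpha . \]
So $\phi_{0,0}$ is surjective. Composing $f_{0,0}$ with a $\Q$-linear section of $\phi_{0,0}$ gives a section of $GV$ with values in $B\Gamma_q^+$.

It remains to frame it. The obstructions lie in $H^j(K(\R,2q+1);\pi_jB\mathrm{SO}(q))$ with $j\ge2q+1$. They vanish, because the coefficients are finite and the reduced homology is uniquely divisible. So the section lifts to $F\Gamma_q$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bott} R. Bott, \emph{On the characteristic classes of groups of diffeomorphisms}, Enseign. Math. 23 (1977).

\bibitem{CS} D. Clausen and P. Scholze, \emph{Analytic stacks}, lecture course, IHES and Bonn, 2023--24.

\bibitem{Ganea} T. Ganea, \emph{A generalization of the homology and homotopy suspension}, Comment. Math. Helv. 39 (1965).

\bibitem{HRT} S. Haller, T. Rybicki and J. Teichmann, \emph{Smooth perfectness for the group of diffeomorphisms}, J. Geom. Mech. 5 (2013); arXiv:math/0409605.

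\bibitem{Hurder} S. Hurder, \emph{The classifying space of smooth foliations}, Illinois J. Math. 29 (1985).

\bibitem{KMM} T. Kitano, Y. Mitsumatsu and S. Morita, \emph{Real analytic lift of foliations of Thurston and Tsuboi}, arXiv:2606.01017.

\bibitem{HTT} J. Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{Mather} J. Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971).

\bibitem{McMillan} B. McMillan, \emph{Foliation surgeries and the concordance groups of foliated spheres}, arXiv preprint, November 2025.

\bibitem{Mizutani} T. Mizutani, \emph{On Thurston's construction of a surjective homomorphism $H_{2n+1}(B\Gamma_n,\Z)\to\R$}, Adv. Stud. Pure Math. 72 (2017).

\bibitem{Morita} S. Morita, \emph{Discontinuous invariants of foliations}, Adv. Stud. Pure Math. 5 (1985).

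\bibitem{Nariman} S. Nariman, \emph{On flat manifold bundles and the connectivity of Haefliger's classifying spaces}, arXiv:2202.00052.

\bibitem{Steinberg} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\bibitem{ThurstonS3} W. Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. 78 (1972).

\bibitem{ThurstonBAMS} W. Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem{ThurstonCMH} W. Thurston, \emph{The theory of foliations of codimension greater than one}, Comment. Math. Helv. 49 (1974).

\bibitem{TsuboiFlow} T. Tsuboi, \emph{On the homomorphism $H_*(B\R^\delta)\to H_*(B\Diff_c^\infty(\R)^\delta)$}, in A f\^ete of topology, Academic Press, 1988.

\bibitem{TsuboiC1} T. Tsuboi, \emph{On the foliated products of class $C^1$}, Ann. of Math. 130 (1989).

\bibitem{TsuboiPL} T. Tsuboi, \emph{Rationality of piecewise linear foliations and homology of the group of piecewise linear homeomorphisms}, Enseign. Math. 38 (1992).

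\end{thebibliography}
\end{document}
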